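\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
  \newtheorem{THM}{Theorem}[section]
  \newtheorem{LEM}[THM]{Lemma}
  \newtheorem{PROP}[THM]{Proposition}
  \newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
  \newtheorem{EX}{Example}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\0}{\varnothing}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Age}{\mathrm{Age}}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\Mov}{\mathrm{Mov}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\osc}{\mathrm{osc}}
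\newcommand{\mor}{\mathit{mor}}

\title{Big Ramsey degrees, rectifiable classes\\ and forbidden homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study when finite small Ramsey degrees imply finite big ones.
  We first prove a partition theorem for strong amalgamation classes of arbitrary arity.
  Its main hypothesis, rectifiability, is an algebraic property of the restriction maps between
  spaces of types. A rectifiable Ramsey class has finite big Ramsey degrees precisely when
  the types of each of its members have finitely many ages.
  We then settle the question for every class defined by forbidding homomorphisms from finitely many
  connected structures. All these classes have finite small Ramsey degrees. We show that
  the universal structure has finite big Ramsey degrees if and only if each minimal forbidden core
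  is assembled from cycles and skeleta of simplices by gluing along faces.
  For graphs the building blocks are cycles and cliques, so that forbidding the 5-wheel or the Petersen graph
  produces infinite big Ramsey degrees.

  \bigskip

  \noindent \textbf{AMS Subj.\ Classification (2020):} 05C55, 05D10, 03C15
\end{abstract}

\section{Introduction}

Let $A$ be a finite substructure of a countably infinite structure $U$, and color the embeddings of $A$ into $U$
with finitely many colors. The \emph{small Ramsey degree} of $A$ is the least $t$ such that, whatever the coloring,
each finite substructure of $U$ has a copy on which at most $t$ colors appear.
The \emph{big Ramsey degree} is obtained by asking for a copy of $U$ itself.
The first number never exceeds the second, and Ma\v sulovi\'c~\cite{Mas} proved that in a categorical setting
the small degree is a minimum of big ones. The opposite direction is much harder. The problem of deciding which
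structures have finite big Ramsey degrees goes back to Kechris, Pestov and Todor\v cevi\'c~\cite{KPT},
and is the main theme of the surveys~\cite{DobICM,HZ}.

For small degrees there is a general theory, due to Hubi\v cka and Ne\v set\v ril~\cite{HN}.
One of its principal applications concerns the class $\Forb(\calF)$ of structures that admit no homomorphism from any
member of a finite family $\calF$ of finite connected structures. This class has a countable universal
member~\cite{CSS,HNuniv}, and its small Ramsey degrees are finite for every~$\calF$.

Big degrees have been treated one family at a time. They are finite for the rationals~\cite{Devlin},
the random graph~\cite{SauerRado}, the Henson graphs~\cite{DobHenson},
finitely constrained binary free amalgamation classes~\cite{Zucker}, the random poset~\cite{Hub}
and unconstrained structures of higher arity~\cite{Hyper,InfLang}.
A sufficient condition for binary structures, in terms of cycles, is given in~\cite{Cycles}, where it is proposed
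as a first step towards an infinite counterpart of~\cite{HN} and where an extension to cliques is announced.
On the other hand, Sauer~\cite{SauerCan} found homogeneous digraphs with infinite big degrees,
and Hu~\cite{Hu} has recently found a finitely constrained ternary free amalgamation class with the same behavior.

In this paper we prove a general theorem on big Ramsey degrees, and use it to determine exactly
which of the classes $\Forb(\calF)$ have finite big degrees.
Section~\ref{sec.prelim} fixes the notation for types and lists the classical results we need.

In Section~\ref{sec.rect} we introduce \emph{rectifiable} classes. Informally, a class is rectifiable if a type over a
large set can be corrected, in a natural way, so as to extend any given type over a smaller set.
To each type we attach its \emph{age}, which records how realizations of the type can be arranged.
Theorem~\ref{thm.main}, whose proof is completed in Section~\ref{sec.proof}, contains the following statement:
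\begin{quote}\slshape
  A rectifiable Ramsey class has finite big Ramsey degrees if and only if each of its members has finitely many ages.
\end{quote}
There is no restriction on arities, and amalgamation need not be free.
The ``if'' part needs only a weak consequence of the Ramsey property, which is easy to check directly.
It also extends to free superpositions (Corollary~\ref{cor.super}).

In Section~\ref{sec.cycles} we verify the hypotheses for colored simplicial complexes in which cycles and skeleta
of simplices are forbidden. In Section~\ref{sec.forb} we show that nothing else can be forbidden (Theorem~\ref{thm.forb}):
\begin{quote}\slshape
  Let $\calF$ consist of cores, with no homomorphisms between distinct members. The universal structure in $\Forb(\calF)$
  has finite big Ramsey degrees if and only if the simplicial complex of each $F \in \calF$ can be obtained from
  cycles and skeleta of simplices by gluing along faces.
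\end{quote}
So the direct infinite analogue of the Hubi\v cka--Ne\v set\v ril theorem fails already for graphs,
and the families for which it holds can be recognized by an algorithm.

Several ideas come from earlier work. Ages of types, and the observation that only the moments at which they change matter,
are due to Sauer~\cite{SauerCan} and Zucker~\cite{Zucker}. The use of the Hales--Jewett theorem in this subject
was initiated by Hubi\v cka~\cite{Hub} and developed in~\cite{Cycles,Succ}.
Rectifiability is a relative of the type-respecting amalgamation property of~\cite{TypeResp}, which gives a Ramsey theorem
for a restricted class of embeddings. Our use of an idempotent follows the Galvin--Glazer proof of Hindman's theorem
(see~\cite{HS}). The lower bound uses Todor\v cevi\'c's oscillation method, which was applied to big Ramsey degrees
in~\cite{HKTZ,Boolean}.

\section{Preliminaries}
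\label{sec.prelim}

Structures are relational and at most countable, substructures are induced, and a structure is denoted by the same letter as
its underlying set. Following~\cite{Mas}, let $T^\mor(A, U)$ be the least $t$ such that every finite coloring of $\Emb(A, U)$
takes at most $t$ values on $\eta \circ \Emb(A, U)$ for some $\eta \in \Emb(U, U)$. We say that $U$
\emph{has finite big Ramsey degrees} if such a $t$ exists for every finite substructure~$A$.
The following is standard (cf.\ \cite[Theorems 6.1 and 7.1]{Mas}).

\begin{LEM}\label{lem.basic}
  Suppose that $U$ has finitely many substructures of each finite size, up to isomorphism.

  $(a)$ $U$ has finite big Ramsey degrees if and only if for each $n$ there is a $t$ such that every finite coloring of $U^n$
  takes at most $t$ values on the $n$-tuples of some copy of~$U$.

  $(b)$ In that case, every structure bi-embeddable with a quantifier-free reduct of $U$ has finite big Ramsey degrees.
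\end{LEM}
\begin{proof}
  For $(a)$, treat the finitely many quantifier-free types of $n$-tuples one after another and compose the self-embeddings.
  For $(b)$, let $\phi$ embed $U'$ into the reduct and let $\psi$ embed the reduct into $U'$. If $\eta \in \Emb(U,U)$
  works for the pullback of a coloring along $\psi$, then $\psi\eta\phi$ works for the coloring itself.
\end{proof}

A \emph{strong Fra\"\i ss\'e class} is a hereditary, isomorphism-closed class $\KK$ of finite structures with the following properties:
it contains the empty structure and a nonempty one; it has finitely many members of each size up to isomorphism; and any two members
which agree on their intersection are substructures of a member. By K\"onig's lemma the last property extends to
countable structures whose finite substructures lie in~$\KK$. All of these embed into the Fra\"\i ss\'e limit, which we denote by~$M$.
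For finite $X \subseteq M$, let $\Aut(M/X)$ be the pointwise stabilizer of~$X$.

For $X, D \in \KK$, a \emph{type of $D$ over $X$} is a member of $\KK$ on the disjoint union $X \sqcup D$ which induces the
given structures on $X$ and~$D$. These types form a finite nonempty set $S_X(D)$. We also allow $D$ to be infinite, in which
case all finite substructures of the type must lie in~$\KK$. Let $\sigma \in S_X(D)$. We write
\begin{itemize}
\item $\sigma \cdot e$ for its pullback along an embedding $e : D' \to D$, and $\sigma[D']$ if $e$ is an inclusion;
\item $j^*\sigma$ for its pullback along an embedding $j : X' \to X$, and $\sigma|X'$ if $j$ is an inclusion.
\end{itemize}
Disjoint subsets $X$ and $D$ of $M$, with $X$ finite, determine a type $\tp(D/X)$. An embedding $e : A \to M \setminus X$
\emph{realizes} the type $\tp(M \setminus X / X) \cdot e$.

We regard $S_X$ as a contravariant functor on the category of members of $\KK$ and embeddings.
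A \emph{transformation} $f : S_{X_1} \times \dots \times S_{X_n} \to S_Y$ is a natural transformation, that is, a family of maps
$S_{X_1}(D) \times \dots \times S_{X_n}(D) \to S_Y(D)$ such that
$$
  f(\sigma_1 \cdot e, \ldots, \sigma_n \cdot e) = f(\sigma_1, \ldots, \sigma_n) \cdot e
$$
for every embedding~$e$. It applies to infinite $D$ as well, by taking unions. For $X \subseteq Y$, a \emph{section}
is a transformation $s : S_X \to S_Y$ with $(s\sigma)|X = \sigma$ for all~$\sigma$.

Let $X \subseteq M$ be finite and let $\nu$ be a type of a subset of $M$ which contains $M \setminus X$.
The \emph{translates} of $\nu$ are the types $\nu \cdot h$ with $h \in \Aut(M/X)$, and $\nu$ is \emph{$X$-invariant} if it equals all of them.
Transformations preserve $X$-invariance. Conversely, by homogeneity, an $X$-invariant type $\nu$ over $Z$
\emph{induces} a transformation
\begin{equation}\label{eq.induced}
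  S_X \to S_Z : \tp(D/X) \mapsto \nu[D].
\end{equation}

If $u$ is an ultrafilter on a set and $c$ is a finite coloring of that set, then $\lim_{x \to u} c(x)$ is the color whose class belongs to~$u$.
We shall use four known results.
\begin{itemize}
\item
  (Hales--Jewett, see \cite{GRS}) For all $m$ and $k$ there is an $n$ such that every $k$-coloring of $\{1, \ldots, m\}^n$ is constant on
  $\{\ell(1), \ldots, \ell(m)\}$ for some \emph{variable word}~$\ell$. Here $\ell$ is a word of length $n$ over $\{1, \ldots, m, \star\}$
  containing $\star$, and $\ell(i)$ results from replacing each $\star$ by~$i$.
\item
  (Gallai, see \cite{GRS}) If $P \subseteq \ZZ^n$ is finite, every finite coloring of $\ZZ^n$ is constant on some set $c + sP$
  with $c \in \ZZ^n$ and $s$ a positive integer.
\item
  (Ellis--Numakura, see \cite{HS}) A nonempty compact Hausdorff semigroup in which all the maps $x \mapsto xy$ are continuous has an idempotent.
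\item
  (\cite{KPT}, and \cite{BPT} for open subgroups) If $\KK$ is a \emph{Ramsey class}, that is, all its small Ramsey degrees for embeddings equal~1,
  then every continuous action of $\Aut(M/X)$ on a nonempty compact Hausdorff space has a fixed point.
\end{itemize}

\section{Rectifiable classes}
\label{sec.rect}

Fix a strong Fra\"\i ss\'e class $\KK$ with limit $M$. We say that $\KK$ is \emph{rectifiable} if for all $X \subseteq Y$ in $\KK$
there is a transformation $\Lambda : S_X \times S_Y \to S_Y$ such that
\begin{equation}\label{eq.rect}
  \Lambda(\sigma, \tau)|X = \sigma \quad\text{and}\quad \Lambda(\tau|X, \tau) = \tau .
\end{equation}
It suffices to check this when $Y$ adds one point to $X$, because for $X \subseteq Y \subseteq Z$ we can put
$\Lambda_{XZ}(\sigma, \tau) = \Lambda_{YZ}(\Lambda_{XY}(\sigma, \tau|Y), \tau)$.

\begin{EX}
  The class of $K_n$-free graphs is rectifiable. For $Y = X \cup \{v\}$, let $\Lambda(\sigma, \tau)$ extend $\sigma$, and join $v$ to $d \in D$
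  exactly when $\tau$ does so and $d$ has the same neighbors in $X$ according to $\sigma$ and to~$\tau$.
  A clique through $v$ is then also a clique of~$\tau$.
\end{EX}

A \emph{configuration} of $A \in \KK$ is a pair $(D, \calE)$ with $D \in \KK$ and $\calE \subseteq \Emb(A, D)$.
The \emph{age} of a type $\tau \in S_X(A)$ is
$$
  \Age(\tau) = \{ (D, \calE) : \text{there is a } \sigma \in S_X(D) \text{ with } \sigma \cdot e = \tau \text{ for all } e \in \calE \}.
$$
The \emph{ages of $A$} are the ages of its types over all $X \in \KK$.
Clearly, $\Age(\tau) \subseteq \Age(f\tau)$ for every transformation~$f$. In particular, extending the parameter set can only shrink the age,
and sections preserve it.

Finally, $\KK$ \emph{has invariant extensions} if for every finite $X \subseteq M$, every $V \in \KK$ and every $\nu \in S_V(M)$
there is an $X$-invariant $\nu' \in S_V(M)$ such that $\nu'[D] = \nu[D]$ for each finite $D$ on which all the translates of $\nu$ agree.
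(This is a weak form of the fixed point property studied in~\cite{MS}.)

\begin{THM}\label{thm.main}
  Let $\KK$ be a rectifiable strong Fra\"\i ss\'e class with limit $M$.

  $(a)$ If $\KK$ has invariant extensions and every $A \in \KK$ has finitely many ages, then $M$ has finite big Ramsey degrees.

  $(b)$ If $\KK$ is a Ramsey class, then $M$ has finite big Ramsey degrees if and only if every $A \in \KK$ has finitely many ages.
\end{THM}

Part $(b)$ follows from $(a)$ and the next proposition, which does not use rectifiability.

\begin{PROP}\label{prop.ramsey}
  A strong Fra\"\i ss\'e class with the Ramsey property has invariant extensions. If one of its members has infinitely many ages,
  then its limit does not have finite big Ramsey degrees.
\end{PROP}
\begin{proof}
  The group $\Aut(M/X)$ acts continuously on the compact space $S_V(M)$. For the first statement, take $\nu'$ to be a fixed point
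  in the closure of the orbit of~$\nu$.

  For the second, identify the underlying set of $M$ with $\NN$. For $m \in M$ and an embedding $e : A \to M$ whose image lies above $m$,
  let $c(m, e)$ be the age of the type realized by $e$ over $\{1, \ldots, m\}$. We claim that every age of $A$ is a value of $c$ on every
  copy $M'$ of~$M$.

  Let $\tau \in S_X(A)$. We may assume that $X \subseteq M'$. Pick $m \in M'$ with $X \subseteq V = \{1, \ldots, m\}$.
  By strong amalgamation there is an embedding $\eta : M \to M'$ which fixes $X$ and maps $M \setminus X$ outside~$V$.
  Let $\nu \in S_V(M \setminus X)$ be the type realized by $\eta$, and let $\nu'$ be a fixed point in the closure of its orbit.
  The transformation $s : S_X \to S_V$ induced by $\nu'$ is a section, so $\Age(s\tau) = \Age(\tau)$.
  On each finite set $\nu'$ coincides with a translate of $\nu$, so $s\tau$ is realized in $M'$. This proves the claim.

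  If $A$ has infinitely many ages, merging values of $c$ gives colorings of $M^{|A|+1}$ which take arbitrarily many values on every copy of~$M$.
  Now apply Lemma~\ref{lem.basic}.
\end{proof}

From here until the end of the proof of Theorem~\ref{thm.main} we assume that $\KK$ is rectifiable and has invariant extensions.
The proof uses these assumptions only through the following three lemmas.

\begin{LEM}\label{lem.lift}
  Let $X \subseteq M$ be finite, and let $\tau \in S_X(A)$ and $\rho \in S_Z(A)$ satisfy $\Age(\tau) \subseteq \Age(\rho)$.
  Then there is an $X$-invariant $\zeta \in S_Z(M)$ such that $\zeta \cdot e = \rho$ for every $e$ which realizes~$\tau$.
  In particular, some transformation $S_X \to S_Z$ maps $\tau$ to~$\rho$.
\end{LEM}
\begin{proof}
  For finite $D \subseteq M \setminus X$, the realizations of $\tau$ in $D$ form a configuration in $\Age(\tau)$, hence in $\Age(\rho)$.
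  By K\"onig's lemma and amalgamation there is a $\nu \in S_Z(M)$ with $\nu \cdot e = \rho$ for all realizations $e$ of~$\tau$.
  All the translates of $\nu$ share this property, so we can take $\zeta = \nu'$.
\end{proof}

\begin{LEM}\label{lem.neutral}
  Let $X \subseteq X'$, $\tau' \in S_{X'}(A)$ and $\tau = \tau'|X$. If $\Age(\tau') = \Age(\tau)$, then $\tau' = q\tau$ for some section
  $q : S_X \to S_{X'}$. In particular, taking $A = \0$, sections always exist.
\end{LEM}
\begin{proof}
  Lemma~\ref{lem.lift} gives $f : S_X \to S_{X'}$ with $f\tau = \tau'$. Put $q\sigma = \Lambda(\sigma, f\sigma)$.
\end{proof}

\begin{LEM}\label{lem.write}
  Let $Y, Z \in \KK$ agree on $X = Y \cap Z$, and let $g : S_Z \to S_Y$ be a transformation with $(g\tau)|X = \tau|X$ for all~$\tau$.
  Then there are a $Y' \in \KK$ on the set $Y \cup Z$, extending both, and a transformation $\Theta : S_Y \times S_Z \to S_{Y'}$ such that
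  $$
    \Theta(\sigma, \tau)|Y = \sigma \quad\text{and}\quad \Theta(g\tau, \tau)|Z = \tau .
  $$
\end{LEM}
\begin{proof}
  We may assume that $Z \subseteq M$ and that $V = Y \setminus X$ is disjoint from~$M$.
  The type $g(\tp(M \setminus Z / Z))$ is a structure on $Y \cup (M \setminus Z)$. It is $Z$-invariant and agrees with $M$
  on $X \cup (M \setminus Z)$. Amalgamating it with $M$ we get a $\nu \in S_V(M)$ whose translates under $\Aut(M/Z)$ all agree on
  $X \cup (M \setminus Z)$. Let $\nu'$ be a $Z$-invariant type which agrees with $\nu$ there, and let $Y'$ be its substructure on $V \cup Z$.

  Viewed as a type of $M \setminus Z$ over $Y'$, the structure $\nu'$ induces a transformation $\hat g : S_Z \to S_{Y'}$
  with $(\hat g\tau)|Y = g\tau$ and $(\hat g\tau)|Z = \tau$. Put $\Theta(\sigma, \tau) = \Lambda(\sigma, \hat g\tau)$, where $\Lambda$ is
  chosen for $Y \subseteq Y'$. By \eqref{eq.rect} we have $\Theta(\sigma,\tau)|Y = \sigma$ and $\Theta(g\tau, \tau) = \hat g\tau$.
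\end{proof}

\section{From finitely many ages to finite big Ramsey degrees}
\label{sec.proof}

We shall build a copy of $M$ point by point, keeping track of the types of the points not yet placed.
An idempotent ultrafilter will ensure that a step which preserves the age of a tuple has no effect on its color.
Each tuple is then affected by a bounded number of steps, and these will be of finitely many kinds.

Let $X \subseteq M$ be finite. A \emph{move from $X$} is a pair $(Y, s)$, where $X \subseteq Y \subseteq M$ is finite and $s : S_X \to S_Y$ is a section.
Let $\Mov_X$ be the set of these moves. For $X \subseteq X' \in \KK$, an \emph{insertion of $X'$ at $X$} is a triple $(Y, j, r)$ such that
$Y \subseteq M$ is finite, $j : X' \to Y$ is an embedding which fixes $X$, and $r : S_{X'} \to S_Y$ is a transformation with
$j^* r\tau = \tau$ for all~$\tau$. In that case $(Y, rq)$ is a move from $X$ for every section $q : S_X \to S_{X'}$.

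\begin{LEM}\label{lem.HJ}
  Let $q_1, \ldots, q_m : S_X \to S_{X'}$ be sections. For every finite coloring of $\Mov_X$ there is an insertion $(Y, j, r)$ of $X'$ at $X$
  such that the moves $(Y, rq_1), \ldots, (Y, rq_m)$ have the same color.
\end{LEM}
\begin{proof}
  Take $n$ from the Hales--Jewett theorem. For a variable word $\ell$ define $\lambda_\ell : S_{X'} \to (S_{X'})^n$ as follows:
  the $p$-th coordinate of $\lambda_\ell \tau$ is $\tau$ if $\ell_p = \star$, and $q_i(\tau|X)$ if $\ell_p = i$.
  We construct $Y \supseteq X$ and a transformation $\Phi : (S_{X'})^n \to S_Y$ such that
  \begin{itemize}
  \item[(1)] $\Phi(\tau_1, \ldots, \tau_n)|X = \tau_1|X$, and
  \item[(2)] for each $\ell$ there is an embedding $j_\ell : X' \to Y$, fixing $X$, with $j_\ell^* \Phi \lambda_\ell \tau = \tau$ for all~$\tau$.
  \end{itemize}
  Start with $Y = X$ and $\Phi(\tau_1, \ldots, \tau_n) = \tau_1|X$, and go through the variable words.
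  To treat $\ell$, apply Lemma~\ref{lem.write} to $g = \Phi\lambda_\ell$ and a copy of $X'$ which meets $Y$ exactly in $X$; this is possible by~(1).
  Choose $p$ with $\ell_p = \star$, and replace $Y$ by $Y'$ and $\Phi$ by
  $$
    (\tau_1, \ldots, \tau_n) \mapsto \Theta(\Phi(\tau_1, \ldots, \tau_n), \tau_p).
  $$
  Now (2) holds for $\ell$. The restriction to the old $Y$ has not changed, so (1) and the earlier instances of (2) still hold.

  Embed the final $Y$ into $M$ over $X$. Each word $i_1 \ldots i_n$ gives a section
  $\sigma \mapsto \Phi(q_{i_1}\sigma, \ldots, q_{i_n}\sigma)$, hence a move, hence a color.
  The section given by $\ell(i)$ is $\Phi\lambda_\ell q_i$. So if $\ell(1), \ldots, \ell(m)$ have the same color,
  the insertion $(Y, j_\ell, \Phi\lambda_\ell)$ is as required.
\end{proof}

\begin{LEM}\label{lem.idem}
  There are ultrafilters $u_X$ on $\Mov_X$, and $w_{X, X'}$ on the insertions of $X'$ at $X$,
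  such that for every finite coloring $c$ of $\Mov_X$ and every section $q : S_X \to S_{X'}$,
  \begin{align}
    \lim_{(Y, s) \to u_X} \; \lim_{(Y', s') \to u_Y} c(Y', s's) &= \lim_{(Y, s) \to u_X} c(Y, s), \label{eq.idem}\\
    \lim_{(Y, j, r) \to w_{X, X'}} c(Y, rq) &= \lim_{(Y, s) \to u_X} c(Y, s). \label{eq.rich}
  \end{align}
\end{LEM}
\begin{proof}
  Let $\Gamma$ be the compact space $\prod_X \beta(\Mov_X)$, where $X$ ranges over the finite subsets of~$M$. Define a product on $\Gamma$ by
  $$
    \lim_{(\gamma\delta)_X} c = \lim_{(Y, s) \to \gamma_X} \; \lim_{(Y', s') \to \delta_Y} c(Y', s's).
  $$
  It is associative, and $\gamma \mapsto \gamma\delta$ is continuous for each~$\delta$.

  Let $R_{X, X'}$ be the set of all $u \in \beta(\Mov_X)$ for which there is an ultrafilter $w$ on the insertions of $X'$ whose image under
  $(Y, j, r) \mapsto (Y, rq)$ is $u$ for every section~$q$. This set is closed, being a projection of a compact set.
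  It is nonempty because the sets of insertions provided by Lemma~\ref{lem.HJ} have the finite intersection property.
  If $X' \subseteq X''$, fix a section $t : S_{X'} \to S_{X''}$. The map $(Y, j, r) \mapsto (Y, j|_{X'}, rt)$ takes insertions of $X''$ to insertions of $X'$,
  which shows that $R_{X, X''} \subseteq R_{X, X'}$. By amalgamation and compactness the closed set
  $$
    R = \{ \gamma \in \Gamma : \gamma_X \in R_{X, X'} \text{ for all } X \subseteq X' \}
  $$
  is nonempty.

  Let $\gamma \in R$ and $\delta \in \Gamma$, and let $w$ witness $\gamma_X \in R_{X, X'}$. Choose $(Y, j, r)$ according to $w$, then $(Y', s')$ according
  to $\delta_Y$, and form the insertion $(Y', j, s'r)$. The resulting ultrafilter witnesses $(\gamma\delta)_X \in R_{X, X'}$.
  So $R$ is a closed subsemigroup of $\Gamma$, and any idempotent $u \in R$ is as required.
\end{proof}

Now fix $A \in \KK$ and assume that every substructure of $A$ has at most $N$ ages.
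Since sections preserve ages, there is a single $Z \in \KK$ such that each age of each $B \subseteq A$ is the age of a type over~$Z$.
The next lemma allows us to bring about every change of age by means of this one~$Z$.

\begin{LEM}\label{lem.event}
  For every finite $X \subseteq M$ there are $X^+ \supseteq X$ and a transformation $\Psi_X : S_X \times S_Z \to S_{X^+}$ with
  $\Psi_X(\sigma, \rho)|X = \sigma$ for all $\sigma$ and $\rho$, such that for all $B \subseteq A$, $\tau \in S_X(B)$ and $\rho \in S_Z(B)$,
  $$
    \Age(\rho) \subseteq \Age(\tau) \quad\text{implies}\quad \Age(\Psi_X(\tau, \rho)) \subseteq \Age(\rho).
  $$
\end{LEM}
\begin{proof}
  Start with the projection onto $S_X$, and go through the finitely many pairs $(\tau, \rho)$ with $\Age(\rho) \subseteq \Age(\tau)$.
  Let $\Psi : S_X \times S_Z \to S_Y$ be the current transformation. By Lemma~\ref{lem.lift} there is an $f : S_Z \to S_X$ with $f\rho = \tau$.
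  Apply Lemma~\ref{lem.write} to $g\rho' = \Psi(f\rho', \rho')$ and a copy of $Z$ disjoint from $Y$, and replace $\Psi$ by
  $(\sigma, \rho') \mapsto \Theta(\Psi(\sigma, \rho'), \rho')$. The new value at $(\tau, \rho)$ restricts to $\rho$ on the copy of $Z$,
  so its age is contained in $\Age(\rho)$. Later steps only extend this type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
  It remains to prove $(a)$. Let $\chi : \Emb(A, M) \to \{1, \ldots, k\}$ be a coloring.

  \medskip

  \emph{Records.}
  A \emph{record} is a triple $h = (X, \phi, \tau)$, where $X \subseteq M$ is finite, $\phi$ maps a subset $A \setminus B$ of $A$ into $X$,
  and $\tau \in S_X(B)$. We define operators $E$, $E_\rho$ ($\rho \in S_Z(A)$) and $E_b$ ($b \in A$) on $k$-colorings $c$ of records:
  \begin{align*}
    (Ec)(h)      &= \lim_{(Y, s) \to u_X} c(Y, \phi, s\tau),\\
    (E_\rho c)(h) &= \lim_{(Y, j, r) \to w_{X, X^+}} c\big(Y, \phi, r\Psi_X(\tau, \rho[B])\big),\\
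    (E_b c)(h)   &= \lim_{(Y, j, r) \to w_{X, X'}} c\big(Y, \phi \cup \{b \mapsto j(o)\}, r\tau'\big).
  \end{align*}
  In the last line $b \in B$. We rename $b$ in the structure $\tau$ to a fixed symbol $o \notin M$, let $X'$ be the substructure on $X \cup \{o\}$,
  and let $\tau'$ be the whole structure, viewed as a type of $B \setminus \{b\}$ over~$X'$. If $b \notin B$ we put $(E_b c)(h) = c(h)$.

  Let $\calO_m$ be the set of all products of these operators, the empty product included, with at most $m$ factors other than~$E$.
  By \eqref{eq.idem} we have $EE = E$. Hence $\calO_m$ is finite, and its size has a bound which depends only on $m$, $|A|$ and $|S_Z(A)|$.

  From now on let $c(X, \phi, \tau) = \chi(\phi)$ if $\phi \in \Emb(A, M)$, and $c(X, \phi, \tau) = 1$ otherwise.
  Let $h_0$ be the only record with $X = \0$, let $K = N|A|$, and put
  $$
    J = \{ (Oc)(h_0) : O \in \calO_K \}.
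  $$
  We shall find a copy of $M$ on which $\chi$ takes values in $J$ only. This suffices, since the bound on $|J|$ does not depend on~$\chi$.
  Call a record $h$ \emph{$m$-good} if $(Oc)(h) \in J$ for all $O \in \calO_m$. Thus $h_0$ is $K$-good.

  \medskip

  \emph{The construction.}
  Let $W = \{v_1, v_2, \ldots\}$ be a second copy of $M$, and let $P_n = \{v_1, \ldots, v_n\}$.
  A \emph{position} $(X, \eta, \sigma)$ consists of a finite $X \subseteq M$, an embedding $\eta : P_n \to X$ for some $n \ge 0$, and a type
  $\sigma \in S_X(W \setminus P_n)$ with $\eta^*\sigma = \tp(W \setminus P_n / P_n)$. We start with $X = \0$.

  In each \emph{step} we first specify an extension $X' \supseteq X$ and a type $\sigma'$ over $X'$. We then choose an insertion $(Y, j, r)$ of $X'$ at $X$,
  and replace $X$ by $Y$ and $\sigma$ by $r\sigma'$. The steps are grouped into rounds.
  Round $n$ starts with $\eta$ defined on $P_{n-1}$, and consists of the following steps.
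  \begin{itemize}
  \item
    One \emph{preparatory step} for each $B \subseteq A$ and each $\pi \in S_{P_n}(B)$. Choose $\rho \in S_Z(B)$ with $\Age(\rho) = \Age(\pi)$.
    By Lemma~\ref{lem.lift} there is a $P_n$-invariant $\zeta \in S_Z(W)$ with $\zeta \cdot e = \rho$ for all realizations $e$ of~$\pi$.
    Put $X' = X^+$ and $\sigma' = \Psi_X(\sigma, \zeta[W \setminus P_{n-1}])$.
  \item
    A final \emph{placing step}. Rename $v_n$ to $o$ in $\sigma$, let $X'$ be the substructure on $X \cup \{o\}$, and let $\sigma'$ be the whole structure,
    viewed as a type of $W \setminus P_n$ over~$X'$. Once the insertion is chosen, put $\eta(v_n) = j(o)$.
  \end{itemize}
  Each step produces a position, so in the end $\eta$ is an embedding $W \to M$.
  By induction, all the types $\sigma$ and $\sigma'$ of round $n$ are $P_n$-invariant.

  \medskip

  Claim: In the placing step of round $n$ we have $\Age(\sigma' \cdot e) = \Age(\sigma \cdot e)$
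  for every $B \subseteq A$ and every embedding $e : B \to W \setminus P_n$.

  Let $\pi$ be the type realized by $e$ over $P_n$. By invariance and \eqref{eq.induced}, both $\Age(\sigma \cdot e)$ and $\Age(\sigma' \cdot e)$ contain $\Age(\pi)$
  throughout the round. So Lemma~\ref{lem.event} applies in the preparatory step for $\pi$, after which $\Age(\sigma \cdot e) \subseteq \Age(\pi)$.
  Steps never enlarge ages, so in the placing step both ages equal $\Age(\pi)$. This proves the Claim.

  \medskip

  \emph{Choosing the insertions.}
  Let $\alpha \in \Emb(A, W)$. In a given position let $B$ consist of those $b \in A$ for which $\eta(\alpha(b))$ is still undefined.
  The \emph{record of $\alpha$} is
  $$
    h = (X, \; \eta\alpha|_{A \setminus B}, \; \sigma \cdot \alpha|_B).
  $$
  Consider the next step, and let $h'$ be the new record of $\alpha$, as a function of the insertion. We assign an operator $E'$ to $\alpha$ and this step as follows.
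  \begin{itemize}
  \item[(i)] If the step places $\alpha(b)$, then $E' = E_b$.
  \item[(ii)] If the step places no point of $\alpha(A)$ and $\Age(\sigma' \cdot \alpha|_B) = \Age(\sigma \cdot \alpha|_B)$, then $E' = E$.
  \item[(iii)] Otherwise the step is preparatory, by the Claim, and $E' = E_{\zeta \cdot \alpha}$.
  \end{itemize}
  For every $k$-coloring $d$ of records we have
  \begin{equation}\label{eq.step}
    \lim_{w_{X, X'}} d(h') = (E'd)(h).
  \end{equation}
  In cases (i) and (iii) this is the definition of $E'$. In case (ii), Lemma~\ref{lem.neutral} gives a section $q$ with
  $\sigma' \cdot \alpha|_B = q(\sigma \cdot \alpha|_B)$, and we apply \eqref{eq.rich}.

  Case (i) occurs $|A|$ times for $\alpha$. As long as $B$ stays the same, the age of $\sigma \cdot \alpha|_B$ never grows, and it shrinks whenever (iii) occurs.
  Moreover, (iii) is impossible when $B = \0$. So, whichever insertions are chosen, cases (i) and (iii) occur at most $K$ times altogether.

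  We maintain the following condition: if (i) and (iii) have so far occurred $i$ times for $\alpha$, then the record of $\alpha$ is $(K - i)$-good.
  Apply \eqref{eq.step} to the colorings $d = Oc$. In case (ii) we have $E\calO_m \subseteq \calO_m$, and in the other cases $E'\calO_{m-1} \subseteq \calO_m$.
  Hence the insertions which preserve the condition for $\alpha$ form a set in $w_{X, X'}$.
  This set depends only on $h$, $i$, $E'$ and $\sigma' \cdot \alpha|_B$. These data take finitely many values as $\alpha$ ranges over $\Emb(A, W)$,
  so one insertion works for all $\alpha$ simultaneously.

  Once all of $\alpha(A)$ has been placed, the record $h$ of $\alpha$ is $0$-good, and therefore $\chi(\eta\alpha) = c(h) \in J$.
\end{proof}

The \emph{free superposition} of classes in disjoint languages consists of the finite structures whose reduct to each language belongs to the corresponding class.
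It preserves the Ramsey property of strong amalgamation classes~\cite{Bod}. For big degrees, such a result is known for structures treated by the
tree theorem of~\cite{Succ} (see~\cite{HZ}). Our proof gives the following.

\begin{COR}\label{cor.super}
  If each of $\KK_1, \ldots, \KK_m$ satisfies the hypotheses of Theorem~\ref{thm.main}$(a)$, then the limit of their free superposition
  has finite big Ramsey degrees. In particular, this holds for rectifiable Ramsey classes whose limits have finite big Ramsey degrees.
\end{COR}
\begin{proof}
  The $i$-th reduct of the limit is the limit of $\KK_i$, and a type in the superposition is an $m$-tuple of types.
  Admit only those transformations which act componentwise. Define the age of a type to be the tuple of the ages of its components, ordered componentwise.
  Call a type $X$-invariant if each component is $X$-invariant in its own class.
  Then \eqref{eq.induced} and Lemmas~\ref{lem.lift}--\ref{lem.write} hold because they hold in each component, and every structure has finitely many ages.
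  The arguments of this section now apply without change. The last statement follows from Proposition~\ref{prop.ramsey}.
\end{proof}

\section{Forbidden cycles and skeleta}
\label{sec.cycles}

A \emph{complex} on a set is a family of its nonempty finite subsets, called \emph{faces}, which contains all singletons and is closed under taking nonempty subsets.
The faces of size 2 form the \emph{graph} of the complex. An \emph{ordered face} is a listing of a face without repetitions.

A \emph{skeleton} is the complex of all nonempty subsets of size at most $k$ of a finite nonempty set, for some $k \ge 2$.
A \emph{cycle} is a graph cycle of length at least~4. If the common vertices of complexes $\Delta_1$ and $\Delta_2$ form a face of both,
then $\Delta_1 \cup \Delta_2$ is obtained by \emph{gluing along a face}.
A complex is \emph{tame} if it can be obtained from cycles and skeleta by finitely many such gluings.

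Fix a finite set $\Omega$ of colors and a bound on the size of faces. A \emph{colored complex} is a complex in which each ordered face has one color.
We view it as a structure in a finite language. A \emph{pattern} is a finite complex in which each ordered face has a list of colors.
An \emph{occurrence} of a pattern in a colored complex is a map on vertices, not necessarily injective, which sends each ordered face to an ordered face whose color is on its list.

\begin{THM}\label{thm.patterns}
  Let $\calP$ be a finite set of patterns on tame complexes, and suppose that some nonempty colored complex omits~$\calP$.
  Then there is a class satisfying the hypotheses of Theorem~\ref{thm.main}$(a)$ whose limit has a quantifier-free reduct which omits $\calP$
  and embeds every countable colored complex omitting~$\calP$.
\end{THM}

We first remove the gluings, by a device of Feder and Vardi~\cite{FV}.

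\begin{LEM}\label{lem.split}
  It suffices to prove Theorem~\ref{thm.patterns} for patterns on cycles and skeleta.
\end{LEM}
\begin{proof}
  Let $\Pi \in \calP$ be glued from $\Pi_1$ and $\Pi_2$ along the ordered face~$\bar s$. Pass to the colors $\Omega \times \{1, 2\}$ and replace every list $\Omega_0$
  by $\Omega_0 \times \{1, 2\}$. Then replace $\Pi$ by the two patterns $\Pi_1$ and $\Pi_2$, keeping on the list of $\bar s$ in $\Pi_i$ only the colors with second coordinate~$i$.

  If $\Pi$ occurs in $G$, then in any refinement of the coloring of $G$ the image of $\bar s$ has some second coordinate $i$, and the new $\Pi_i$ occurs.
  If $\Pi$ does not occur, then for each ordered face of $G$ there is an $i$ such that no occurrence of $\Pi_i$ maps $\bar s$ to it. Take this $i$ as its second coordinate.
  So $G$ omits the old patterns if and only if some refinement omits the new ones. Each such replacement removes one gluing.
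\end{proof}

Assume now that all the patterns are on cycles and skeleta. For each cycle pattern, with vertices $c_0, c_1, \ldots, c_n = c_0$, take $n + 1$ new symbols
$q_0, \ldots, q_n$, and let $Q$ be the set of all these symbols. Write $\hat G = G \times Q$.
Let $\KK$ consist of the finite colored complexes $G$ together with a quasi-order $\le$ on $\hat G$, coded by $|Q|^2$ binary relations on $G$, such that
\begin{itemize}
\item[(K1)] no skeleton pattern occurs in $G$;
\item[(K2)] $(a, q_{i-1}) \le (b, q_i)$ whenever $c_{i-1} \mapsto a$, $c_i \mapsto b$ is an occurrence of the part of a cycle pattern on $\{c_{i-1}, c_i\}$;
\item[(K3)] $(a, q_0) \not\le (a, q_n)$ for every $a \in G$ and every cycle pattern.
\end{itemize}
By (K2) and (K3), no cycle pattern occurs in a member of~$\KK$. Conversely, if a colored complex omits $\calP$, then the quasi-order generated by (K2) satisfies (K3).

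The class $\KK$ has strong amalgamation. Take the union of the complexes and the transitive closure of the union of the quasi-orders.
The latter induces the original quasi-orders. An occurrence of a skeleton lies on one side, because any two of its vertices form a face.

\begin{LEM}\label{lem.Krect}
  The class $\KK$ is rectifiable.
\end{LEM}
\begin{proof}
  Let $Y = X \cup \{v\}$, $\sigma \in S_X(D)$ and $\tau \in S_Y(D)$. Call $D_0 \subseteq D$ \emph{honest} if $\sigma[D_0] = (\tau|X)[D_0]$.
  Subsets of honest sets are honest. The type $\Lambda(\sigma, \tau)$ will extend both $\sigma$ and~$Y$.
  Its faces containing $v$ are those faces $T \ni v$ of $\tau$ for which $T \cap D$ is honest, with the colors they have in~$\tau$. This defines a colored complex.

  Next we define the quasi-order. Below, $x$ ranges over $\hat X$, $y$ over $\{v\} \times Q$, and $z$ over~$\hat D$.
  Comparisons between $x$ and $z$ are always taken in~$\sigma$. Call the comparison $y \le z$ \emph{safe} if for all $x$,
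  $$
    x \le y \Rightarrow x \le z \quad\text{and}\quad z \le x \Rightarrow y \le x.
  $$
  We put $y \le z$ if
  \begin{itemize}
  \item[(A)] $y \le x \le z$ for some $x$, or
  \item[(B)] $y \le z$ holds in $\tau$ and is safe.
  \end{itemize}
  The comparisons $z \le y$ are defined dually. Note that comparisons given by (A) are safe as well.

  Let us check transitivity. Only chains of three elements which contain both a $y$ and a $z$ need attention.
  Those which also contain an $x$ are covered by (A) and by safety. Each of (A) and (B) is preserved when $y$ is decreased or $z$ is increased,
  which together with the dual statement covers the chains $y' \le y \le z$ and $y \le z \le z'$ and their duals.
  There remain $z \le y \le z'$ and $y \le z \le y'$. If both comparisons come from (B), we use transitivity in~$\tau$.
  Otherwise we insert the element $x$ provided by (A) and use the cases already treated.

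  If $\{d\}$ is honest, the comparisons between $v$ and $d$ are exactly those of~$\tau$. This gives (K2), and (K3) concerns single vertices only.
  For (K1), suppose that a skeleton with faces of size at most $k$ occurs. The occurrence is injective and passes through~$v$.
  Let $T$ be one of its faces. If $v \in T$ or $T \subseteq D$, then $T$ is a face of $\tau$ with the same colors.
  Otherwise $T$ meets $X$, so $(T \cap D) \cup \{v\}$ has at most $k$ elements and is a face of the occurrence.
  Then $T \cap D$ is honest, and again $T$ is a face of $\tau$ with the same colors. So the pattern occurs in $\tau$, which is impossible.

  The structure defined on $Y \cup D_0$ depends only on $\sigma[D_0]$ and $\tau[D_0]$, so $\Lambda$ is a transformation.
  If $\sigma = \tau|X$, then $D$ is honest and $\Lambda(\sigma, \tau) = \tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.patterns}]
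  It remains to check two hypotheses for~$\KK$.

  Let $\nu \in S_V(M)$. Let the quasi-order of $\nu'$ be the intersection of the quasi-orders of the translates of~$\nu$. Let its faces be the sets which
  are faces of all the translates and on which they all induce the same colored complex. Then $\nu'$ satisfies (K1)--(K3), is invariant, and agrees with $\nu$ wherever the
  translates agree. So $\KK$ has invariant extensions.

  Let $\tau \in S_X(A)$ and let $(D, \calE)$ be a configuration. By amalgamation, its membership in $\Age(\tau)$ does not change if we shrink $D$ to the union of the
  images of the maps in~$\calE$, so assume that $D$ is this union. Place a copy of $\tau$ on $X \sqcup e(A)$ for each $e \in \calE$.
  These copies and $D$ prescribe all the comparisons, and deleting faces preserves (K1)--(K3).
  Hence $(D, \calE) \in \Age(\tau)$ if and only if the copies agree on their overlaps and their union with $X$ and $D$ lies in~$\KK$.
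  A failure involves boundedly many vertices and faces, and is therefore witnessed by at most $b$ members of $\calE$, where $b$ depends only on~$\KK$.
  So $\Age(\tau)$ is determined by its configurations with at most $b|A|$ vertices, and $A$ has finitely many ages.
\end{proof}

\begin{EX}
  Rules (A) and (B) also show that the finite partial orders and the finite linear orders are rectifiable.
  Indeed, $y \le z \le y$ would make $y$ equivalent to some $x$, or would hold in~$\tau$.
  In a linear order, either (A) compares $y$ and $z$, or they determine the same cut of $X$ and both comparisons are safe.
  Ages are counted as above. Invariant extensions are obtained by intersection for partial orders, and from Ramsey's theorem and Proposition~\ref{prop.ramsey} for linear orders.
  Thus Corollary~\ref{cor.super} applies to any finite superposition of these two classes and the classes of Theorem~\ref{thm.patterns}.
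\end{EX}

\section{Forbidden homomorphisms}
\label{sec.forb}

Let $L$ be a finite relational language, some of whose symbols may be required to denote symmetric relations.
In this section the entries of every tuple in a relation are distinct, so graphs, digraphs and hypergraphs are all included.
(The general case reduces to this one: introduce a symbol for each pattern of repetitions, and forbid all quotients of the forbidden structures.)

The complex $\Delta(F)$ of an $L$-structure $F$ consists of the singletons and the nonempty sets contained in a tuple of some relation.
We call $F$ \emph{connected} if the graph of $\Delta(F)$ is connected, and a \emph{core} if it is finite and all its endomorphisms are automorphisms.
Let $\calF$ be a finite family of finite connected structures, and let $\Forb(\calF)$ be the class of countable structures which admit no homomorphism from a member of~$\calF$.
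We assume that this class has a nonempty member. It then has an infinite \emph{universal} member, into which all the others embed~\cite{CSS,HNuniv}.
Call $\calF$ \emph{reduced} if it consists of cores and has no homomorphisms between distinct members. Every family can be replaced by a reduced one without changing $\Forb(\calF)$.

\begin{THM}\label{thm.forb}
  Let $\calF$ be a reduced finite family of connected structures and let $U$ be universal in $\Forb(\calF)$. Then $U$ has finite big Ramsey degrees
  if and only if $\Delta(F)$ is tame for every $F \in \calF$.
\end{THM}

We first identify the obstruction to tameness. A \emph{trap} in a complex is a quadruple $(x, B, Y, C)$, where $\{x\}$, $B$, $Y$ and $C$ are disjoint sets of vertices, such that
\begin{itemize}
\item[(T1)] $Y$ is nonempty and connected, every vertex of $B \cup \{x\}$ has a neighbor in $Y$, and no face containing $B$ meets~$Y$;
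\item[(T2)] either $C = \0$ and $B \cup \{x\}$ is a face, or $C$ is connected, every vertex of $B \cup \{x\}$ has a neighbor in $C$, and no edge joins $C$ to~$Y$.
\end{itemize}
Note that (T1) forces $|B| \ge 2$, and that a trap in an induced subcomplex is a trap in the whole complex.

\begin{LEM}\label{lem.trap}
  A finite connected complex without traps is tame.
\end{LEM}
\begin{proof}
  We use induction on the number of vertices.

  Suppose first that the graph is complete, and let $k$ be the largest size of a face. Let $T$ be a face of size $k$, $x \in T$ and $y \notin T$.
  Since $(x, T \setminus \{x\}, \{y\}, \0)$ is not a trap, $(T \setminus \{x\}) \cup \{y\}$ is a face. Repeating such exchanges, we see that all $k$-sets are faces,
  so the complex is a skeleton.

  Otherwise the graph has a \emph{minimal separator}, that is, a set $S$ which is minimal among those separating some two given nonadjacent vertices.
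  Every vertex of $S$ has neighbors in both of the components $C_1$, $C_2$ of the complement of $S$ which contain these two vertices.

  Suppose that some minimal separator $S$ is a clique. We show that it is a face. This is clear if $|S| \le 2$, so let $|S| \ge 3$, $v \in S$ and $B = S \setminus \{v\}$.
  Since $(v, B, C_1, C_2)$ is not a trap, $B \cup \{c\}$ is a face for some $c \in C_1$. Among all $c \in C_1 \cup \{v\}$ with this property, choose one closest to $v$ in the graph
  induced on $C_1 \cup \{v\}$. If $c \ne v$, let $Y$ be a shortest path from $v$ to $c$ in this graph, with $c$ removed. Then $(c, B, Y, \0)$ is a trap.
  So $c = v$ and $S$ is a face. The complex is now glued along $S$ from its subcomplexes on $C_1 \cup S$ and on the complement of $C_1$, which are tame by induction.

  Finally, suppose that every minimal separator $S$ contains two nonadjacent vertices $a$ and~$b$. A third vertex $x \in S$ would give the trap $(x, \{a, b\}, C_1, C_2)$.
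  So all minimal separators have size~2. Shortest paths from $a$ to $b$ through $C_1$ and through $C_2$ form an induced cycle $H$ of length at least~4.
  Suppose that the complement of $H$ has a component, and consider its set of neighbors on~$H$. If two of them are nonadjacent, they are joined by three internally
  disjoint paths, and a minimal separator between them has size at least~3. Otherwise this set is a clique which separates the component from a vertex of $H$,
  and so contains a minimal separator. Both are impossible, so the complex is the cycle~$H$.
\end{proof}

\begin{PROP}\label{prop.infinite}
  Let $\calF$ and $U$ be as in Theorem~\ref{thm.forb}. If $\Delta(F)$ has a trap $(x, B, Y, C)$ for some $F \in \calF$, then some substructure of $U$ with
  at most $2|B| + 1$ vertices has infinite big Ramsey degree.
\end{PROP}
\begin{proof}
  Let $X = F \setminus (B \cup Y \cup C)$, so that $x \in X$. Call a tuple in a relation of $F$ \emph{inner} if it meets $Y$, and \emph{outer} otherwise.
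  An inner tuple avoids $C$ and misses at least one vertex of~$B$.

  Identify the underlying set of $U$ with~$\NN$. For maps $\xi : X \to U$ and $\alpha : B \to U$, let $t(\xi, \alpha)$ be the least $n$ such that
  $\xi \cup \alpha \cup \upsilon$ preserves all inner tuples for some $\upsilon : Y \to \{1, \ldots, n\}$. Put $t(\xi, \alpha) = \infty$ if there is no such~$n$.
  For $m \in U$ consider the finite set
  $$
    I(m, \alpha) = \big\{ t(\xi, \alpha) : \xi \in \{1, \ldots, m\}^X \big\} \setminus \{\infty\}.
  $$
  For finite $I, I' \subseteq \NN$, list the symmetric difference in increasing order, and let $\osc(I, I')$ be the number of maximal runs of elements from the same set.
  Fix $r \ge 1$ and color $U \times U^B \times U^B$ by
  $$
    \chi(m, \alpha, \alpha') = \min\big\{ 2r, \; \osc(I(m, \alpha), I(m, \alpha')) \big\}.
  $$
  We shall show that $\chi$ takes all the values $2, \ldots, 2r$ on every copy $U'$ of~$U$. Since $r$ is arbitrary, the proof of Lemma~\ref{lem.basic}$(a)$ then gives the proposition.

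  Let $H = \{ c \in \ZZ^B : \sum_b c(b) = 0 \}$. For $\nu = (\nu_1, \ldots, \nu_r) \in (\ZZ^B)^r$ define
  $$
    \alpha_\nu : B \to B \times \ZZ^r : b \mapsto (b, \nu_1(b), \ldots, \nu_r(b)).
  $$
  We build a structure $G$. Its vertex set is the disjoint union of $B \times \ZZ^r$ and, for $1 \le j \le r$, of a copy $X_j$ of $X$,
  copies $Y_{j, c}$ of $Y$ for $c \in H$, and copies $C_{j, \nu}$ of $C$ for all $\nu$ with $\nu_j \notin H$. Let $\xi_j : X \to X_j$ be the natural map.
  For each $j$ and $\nu$ we add the following tuples to the corresponding relations:
  \begin{itemize}
  \item if $\nu_j \in H$, the images of all inner tuples under $\xi_j$, $\alpha_\nu$ and $Y \to Y_{j, \nu_j}$;
  \item if $\nu_j \notin H$, the images of all outer tuples under $\xi_j$, $\alpha_\nu$ and $C \to C_{j, \nu}$.
  \end{itemize}

  \medskip

  Claim 1: $G \in \Forb(\calF)$.

  The natural projection $\pi : G \to F$ is a homomorphism. As $\calF$ is reduced, we only have to exclude a homomorphism $h : F \to G$.
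  Since $F$ is a core, we may assume that $\pi h$ is the identity. Then $h|_B = \alpha_\nu$ for a unique~$\nu$.
  Because $Y$ is connected, $h(Y) = Y_{j, c}$ for some $j$ and~$c$. Each vertex of $B \cup \{x\}$ lies in an inner tuple, so $h(x) \in X_j$ and $\nu_j = c \in H$.

  If $C = \0$, some outer tuple contains $B \cup \{x\}$, and its image shows that $\nu_j \notin H$.
  If $C \ne \0$, then $h(C) = C_{j', \nu'}$ by connectedness. The tuples joining $C$ to $B \cup \{x\}$ give $j' = j$ and $\nu' = \nu$, so again $\nu_j \notin H$.
  This contradiction proves Claim~1.

  \medskip

  By universality we may assume that $G \subseteq U'$. Fix $m \in U'$ above $X_1 \cup \dots \cup X_r$.

  Let $1_b$, $b \in B$, be the standard basis of~$\ZZ^B$. A \emph{corner} is a set $\{ \beta - s 1_b : b \in B \} \subseteq H$, where $\beta \in \ZZ^B$ and $s = \sum_b \beta(b) \ne 0$.
  Fix $b_0 \in B$. By Gallai's theorem, applied in $H \cong \ZZ^{|B| - 1}$ to $\{ 1_{b_0} - 1_b : b \in B \}$, every finite coloring of $H$ has a monochromatic corner.
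  So there is an ultrafilter $p$ on $H$ each member of which contains a corner. We say that a statement holds for \emph{almost all} $\nu \in H^r$
  if it holds for $p$-almost all $\nu_1$, for $p$-almost all $\nu_2$, and so on.

  For $\xi \in \{1, \ldots, m\}^X$, let the \emph{level} of $\xi$ be the least $\ell \in \{0, \ldots, r\}$ for which there is a function $g_\xi$ with
  $t(\xi, \alpha_\nu) = g_\xi(\nu_1, \ldots, \nu_\ell)$ for almost all $\nu \in H^r$.

  \medskip

  Claim 2: The level of $\xi_j$ is~$j$.

  For $\nu \in H^r$ we have $t(\xi_j, \alpha_\nu) \le \max Y_{j, \nu_j}$. Once $\nu_1, \ldots, \nu_j$ are fixed, only finitely many values are possible, so the level is at most~$j$.

  Suppose that it is smaller. Then we can fix $\nu_1, \ldots, \nu_{j-1}$ so that $t(\xi_j, \alpha_\nu)$ has the same finite value for almost all $(\nu_j, \ldots, \nu_r)$.
  Hence there is a single $\upsilon : Y \to U$ such that $\xi_j \cup \alpha_\nu \cup \upsilon$ preserves the inner tuples for almost all $(\nu_j, \ldots, \nu_r)$.
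  By the choice of $p$ there are a corner $\{ \beta - s 1_b : b \in B \}$ and $\nu_{j+1}, \ldots, \nu_r$ such that this holds whenever $\nu_j$ is a point of the corner.

  Now put $\nu_j = \beta$. Each inner tuple misses some $b \in B$, and $\beta$ agrees with $\beta - s 1_b$ outside~$b$.
  So $\xi_j \cup \alpha_\nu \cup \upsilon$ still preserves all inner tuples. Since $\beta \notin H$, extending this map by $C \to C_{j, \nu}$ preserves the outer tuples as well.
  We have obtained a homomorphism $F \to U$, which is impossible. This proves Claim~2.

  \medskip

  Let $\xi$ have level $\ell \ge 1$. By minimality of $\ell$, for almost all $(\nu_1, \ldots, \nu_{\ell - 1})$ the map $\nu_\ell \mapsto g_\xi(\nu_1, \ldots, \nu_\ell)$
  is not constant on any member of~$p$. So, for every $n$, its value is finite and larger than $n$ for $p$-almost all~$\nu_\ell$.
  There are only finitely many maps~$\xi$. We can therefore choose $\nu_1, \ldots, \nu_r$ one after another, each from a suitable member of $p$, so that
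  $$
    I(m, \alpha_\nu) = I_0 \cup I_1 \cup \dots \cup I_r,
  $$
  where $I_\ell$ is the set of finite values $g_\xi(\nu_1, \ldots, \nu_\ell)$ with $\xi$ of level~$\ell$.
  The set $I_0$ does not depend on our choices. For $\ell \ge 1$ the set $I_\ell$ is nonempty by Claim~2. It is determined when $\nu_\ell$ is chosen,
  and at that moment it can be made to lie above any given number.

  Choose two such sequences $\nu$ and $\nu'$, interleaving the $2r$ choices in any order, and putting each new set above $I_0$ and all the earlier ones.
  Then $\osc(I(m, \alpha_\nu), I(m, \alpha_{\nu'}))$ is the number of runs in the interleaving, which can be any of $2, \ldots, 2r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.forb}]
  If some $\Delta(F)$ is not tame, apply Lemma~\ref{lem.trap} and Proposition~\ref{prop.infinite}.

  Suppose that all the $\Delta(F)$ are tame. Take the subsets of $L$ as colors, and bound the size of faces by the largest arity.
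  A colored complex defines an $L$-structure: a symbol $R$ holds on an ordered face of the right length if it belongs to the color of that ordered face
  (for symmetric $R$, to the colors of all its reorderings). Every $L$-structure arises in this way.
  Turn each $F \in \calF$ into a pattern on $\Delta(F)$, where the list of $\bar s$ consists of the colors containing all the symbols which hold on $\bar s$ in~$F$.
  Occurrences of this pattern in a colored complex are precisely the homomorphisms from $F$ to the $L$-structure it defines.

  By Theorems~\ref{thm.patterns} and~\ref{thm.main}, some structure with finite big Ramsey degrees has a quantifier-free reduct which is universal in $\Forb(\calF)$.
  This reduct is bi-embeddable with $U$, and Lemma~\ref{lem.basic}$(b)$ completes the proof.
\end{proof}

\begin{COR}
  Let $\calF$ be a reduced finite family of connected graphs. The universal graph in $\Forb(\calF)$ has finite big Ramsey degrees if and only if
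  every member of $\calF$ can be obtained from complete graphs and cycles by gluing along vertices and edges.
  Otherwise some graph with at most five vertices has infinite big Ramsey degree in it.
\end{COR}
\begin{proof}
  The skeleta which are graphs are the complete graphs. In a graph, any two vertices of $B$ can replace $B$ in a trap.
\end{proof}

\begin{EX}
  The wheel with five spokes and the Petersen graph are 3-connected cores which are not complete. So they are not tame, and forbidding either of them gives a universal graph
  with finite small and infinite big Ramsey degrees.

  Among hypergraphs, the complete $k$-uniform ones are skeleta, and every reduced family assembled from them and from loose cycles of length at least~4
  by gluing along faces gives finite big Ramsey degrees. The Fano plane is a core whose graph is complete but whose complex is not a skeleton, so forbidding it gives infinite ones.
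\end{EX}

For the classes $\Forb(\calF)$, then, Theorem~\ref{thm.main} accounts for every case in which the big Ramsey degrees are finite.
We have not proved that this is so for other classes. Is every homogeneous structure with strong amalgamation in a finite relational language, whose big Ramsey degrees are finite,
bi-embeddable with a reduct of the limit of a class as in Theorem~\ref{thm.main}$(a)$?

\end{document}
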